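\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\dd}{{\rm \,d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\sn}[1]{[\![#1]\!]}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The final period of decay\\ of homogeneous 2D Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
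Homogeneous turbulence at low Reynolds number is expected to end in a ``final period of decay'', during which the mean energy follows a power law. We prove this for the Navier--Stokes equations in the whole plane, with stationary Gaussian data of small variance. These data have infinite energy and contain regions of arbitrarily large Reynolds number. If the initial energy spectrum behaves like $k^\alpha$ near the origin, with $1<\alpha<3$, the mean energy is asymptotic to that of the heat flow. If it behaves like $k^3$ or vanishes faster, the mean energy is asymptotic to $c\,t^{-2}$ and the rescaled velocity has a Gaussian limit. The constant $c$ is strictly larger than the linear theory predicts. The excess is the variance of the complex amplitude that governs the hexagonal far field of localized flows.
\end{abstract}

\section{Introduction}

This paper is about the large time behavior of the system
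\begin{equation}
\left\{
\begin{aligned}
&\partial_t u+\nabla\cdot(u\otimes u)=\Delta u-\nabla p,\\
&\nabla\cdot u=0,\qquad u(\cdot,0)=u_0,
\end{aligned}
\right.
\qquad x\in\R^2,\ t>0.
\tag{NS}
\end{equation}
We always understand it in the integral form
\begin{equation}\label{NSI}
u(t)=e^{t\Delta}u_0-\int_0^tF(t-\sigma)*(u\otimes u)(\sigma)\dd\sigma,
\tag{NSI}
\end{equation}
where $F(t)$ is the kernel of $e^{t\Delta}\mathbb P\,{\rm div}$ and $\mathbb P$ is Leray's projector.

For a localized flow, Brandolese \cite{Bra} showed that the far field is described by the complex number $\int_0^t\!\int(u_1+iu_2)^2$. Its modulus gives the speed at large distances, and its argument gives the orientation of a hexagonal pattern. By a theorem of Miyakawa and Schonbek \cite{MS}, its limit as $t\to\infty$ decides whether the nonlinearity prevents fast energy decay.

These results are the finite energy side of an older question. In homogeneous turbulence, $u_0$ is a random field whose law is invariant under translations, and one asks how the mean energy $\EE|u(x,t)|^2$ decays. Batchelor and Townsend \cite{BT} described a final period of decay by discarding the nonlinear term. Batchelor and Proudman \cite{BP} then argued that the algebraic tails created by the pressure modify the largest eddies, which are the ones that survive. Both arguments take for granted that the flow eventually becomes linear. In two dimensions, the simulations of Chasnov \cite{Cha} indicate that the final period occurs below a critical Reynolds number, and not above it.

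We prove that the final period does occur for planar Gaussian data of small variance, and we find its exact law. Roughly speaking, the results are these.
\begin{itemize}
\item[i)] If the energy spectrum of $u_0$ behaves like $k^\alpha$ as $k\to0$, with $1<\alpha<3$, then $\EE|u|^2\sim\EE|e^{t\Delta}u_0|^2\sim c\,t^{-(1+\alpha)/2}$. This is the \emph{permanence of large eddies}. The excluded endpoint $\alpha=1$ is critical for the scaling of (NS). See Theorem~\ref{th:perm}.
\item[ii)] If the spectrum behaves like $k^3$ or vanishes faster, permanence fails. One has $\EE|u|^2\sim c\,t^{-2}$ with $c>0$, even when the heat flow decays exponentially. The nonlinear part of $c$ is given by the large scale variance of
\begin{equation}\label{z}
z(x)=\int_0^\infty(u_1+iu_2)^2(x,t)\dd t .
\end{equation}
See Theorem~\ref{th:final}.
\item[iii)] In the second case, the rescaled velocity converges in law to a Gaussian field. The nonlinear part of this field is a superposition of the hexagonal profiles of \cite{Bra}, with a complex white noise as amplitude. See Theorem~\ref{th:gauss}.
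\end{itemize}

Small variance does not make this a small data problem. Almost surely, $e^{t\Delta}u_0$ is unbounded for every $t$. Hence $u_0$ lies outside $BMO^{-1}$, and the theorem of Koch and Tataru \cite{KT} does not apply. A positive fraction of the plane is occupied by flow at large Reynolds number. Our strategy is an induction on scales. It shows that these regions die out before they can combine, and that they amplify perturbations too little to destroy the decorrelation of distant eddies.

\section{Statement of the main results}

Let $\xi$ be a standard white noise on $\R^2$, defined on a probability space $(\Omega,\PP)$. Fix $0<s\le1$ and a smooth divergence-free field $K\colon\R^2\to\R^2$, $K\not\equiv0$, with
\begin{equation}\label{K}
|\nabla^jK(x)|\le C_j(1+|x|)^{-2-s}\quad(j\ge0),\qquad|\widehat K(k)|\le C|k|^s .
\end{equation}
Here $\widehat K(k)=\int e^{-ik\cdot x}K(x)\dd x$. We write $\widehat K(k)=ik^\perp m(k)$, with $k^\perp=(-k_2,k_1)$. For instance, $m$ may be $|k|^{s-1}$ times a real even Schwartz function. The datum is
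\[
u_0=\eps K*\xi,\qquad 0<\eps\le1 .
\]
Let $\Box_R=[-R/2,R/2)^2$, and let $\xi^R$ be the periodic extension of $\xi|_{\Box_R}$. We denote by $u^R$ the smooth periodic solution with datum $\eps K*\xi^R$. The homogeneous flow is the limit of these solutions as $R\to\infty$. Throughout, $s'=\min(2s,1)$.

\begin{theorem}\label{th:perm}
There is $\eps_0=\eps_0(K)>0$ such that the following holds for $\eps\le\eps_0$. Almost surely, $u^{2^n}$ converges locally uniformly in $\R^2\times[0,\infty)$ to a solution $u$ of \eqref{NSI}. Its law is invariant under translations in $x$. For all $p<\infty$ and $\delta>0$,
\begin{equation}\label{moments}
\begin{aligned}
\|u(x,t)\|_{L^p(\Omega)}&\le C_{p,\delta}(1+t)^{-(1+s)/2+\delta},\\
\|u(x,t)-e^{t\Delta}u_0(x)\|_{L^p(\Omega)}&\le C_{p,\delta}(1+t)^{-(1+s')/2+\delta}.
\end{aligned}
\end{equation}
In particular, if $s<1$ and $|\widehat K(k)|/|k|^s\to a$ as $k\to0$, then
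\[
\lim_{t\to\infty}t^{1+s}\,\EE|u(x,t)|^2=\frac{\eps^2a^2}{2\pi}\int_0^\infty\varrho^{1+2s}e^{-2\varrho^2}\dd\varrho .
\]
\end{theorem}

For $s=1$, the two terms in \eqref{NSI} can have the same size.

\begin{theorem}\label{th:final}
Let $s=1$, let $m$ be continuous at the origin, and let $\eps\le\eps_0$. With $z$ as in \eqref{z}, the limit
\[
\mathcal V=\lim_{t\to\infty}8\pi t\;\EE\bigl|e^{t\Delta}z(x)-\EE z\bigr|^2
\]
exists and is finite, and
\begin{equation}\label{law}
\lim_{t\to\infty}t^2\,\EE|u(x,t)|^2=\frac1{16\pi}\Bigl(\eps^2m(0)^2+\frac{\mathcal V}8\Bigr).
\end{equation}
Moreover,
\begin{equation}\label{Vexp}
\mathcal V=\frac{\eps^4}{8\pi^2}\int_{\R^2}|m(k)|^4\dd k+O(\eps^{9/2}).
\end{equation}
So, after decreasing $\eps_0$, one has $\mathcal V>0$ for all $0<\eps\le\eps_0$.
\end{theorem}

\begin{theorem}\label{th:gauss}
Under the same assumptions, the finite-dimensional distributions of $x\mapsto t\,u(\sqrt t\,x,t)$ converge, as $t\to\infty$, to those of
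\[
\mathcal U=\eps m(0)\nabla^\perp e^\Delta\zeta_0-\frac12F(1)*
\begin{pmatrix}\zeta_1&\zeta_2\\ \zeta_2&-\zeta_1\end{pmatrix}.
\]
Here $(\zeta_0,\zeta_1,\zeta_2)$ is a Gaussian white noise with possibly correlated components. The variance per unit area is $1$ for $\zeta_0$, and $\mathcal V$ for $\zeta_1+i\zeta_2$.
\end{theorem}

\begin{example}
Suppose that $\widehat K$ is smooth and supported in an annulus. Then $\EE|e^{t\Delta}u_0|^2$ decays exponentially, whereas $\EE|u|^2\sim\mathcal V/(128\pi t^2)$. For localized flows, the corresponding lower bound needs a non-symmetry condition on the solution \cite{MS,Bra}. Here no condition is needed. If $m$ is radial, the mean of $z$ vanishes, but its fluctuations do not.
\end{example}

For finite energy flows, the analogues of these theorems are due to Schonbek \cite{Sch}, Wiegner \cite{Wie}, Fujigaki and Miyakawa \cite{FM}, and Miyakawa and Schonbek \cite{MS}. They rely on the integrability of $u\otimes u$, which has to be replaced here by a quantitative decorrelation estimate. Homogeneous statistical solutions were constructed by Vishik and Fursikov \cite{VF}; see also \cite{Bas}, and \cite{ILN} for the Euler equations with non-decaying random data. For bounded planar data, the uniformly local energy method of Zelik and Gallay \cite{Zel,Gal} bounds the growth of the velocity and gives decay of averages of the enstrophy. We know of no earlier proof that the mean energy of the flows considered here tends to zero.

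The induction follows the pattern of multiscale analysis in disordered systems, as in \cite{FS,BK}. It uses weighted energy estimates in the spirit of \cite{Zel,Gal}, Schonbek's Fourier splitting, and the Gaussian isoperimetric inequality. The specific obstacle is that energy is critical in the plane. The usual estimates allow a region of energy $\mathcal E$ to live for a time $e^{C\mathcal E}$ and to amplify perturbations by $e^{C\mathcal E}$. In a box of side $R$ we must deal with energies slightly above $\log R$, so these estimates do not close. We gain a power of $\mathcal E$ in both exponents. The second gain requires a stability estimate for arbitrarily large perturbations under a purely local hypothesis, Lemma~\ref{lem:large}.

\begin{remark}
Smallness of $\eps$ is used in the induction only to start it. In view of \cite{Cha}, some such restriction is probably necessary. Our proof covers neither the critical case $s=0$ nor dimension three.
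\end{remark}

\section{The kernel $F$, weights and Gaussian estimates}

We write $\lambda=\lambda(t)=\sqrt{1+t}$. A tilde denotes the heat flow with the same datum, so that $\tilde u(t)=e^{t\Delta}u(0)$. Constants may depend on $K$ and $s$, but never on $\eps$. If $D$ is a square, $cD$ is the concentric square dilated by $c$.

\subsection{Bounded solutions}

Recall that $F(x,t)=t^{-3/2}F(x/\sqrt t,1)$, that $\int F(t)=0$, and that
\begin{equation}\label{F}
|F(x,t)|\le C(|x|+\sqrt t)^{-3}.
\end{equation}
By a \emph{bounded solution} we mean the global solution of \eqref{NSI} with a divergence-free datum in $C_b^\infty(\R^2)$. Its vorticity $\omega=\curl u$ obeys the maximum principle. By \cite{Zel} and \cite[Theorem 1.2]{Gal},
\begin{equation}\label{Zelik}
\|u(t)\|_\infty\le C\|u(0)\|_\infty\bigl(1+t\|\omega(0)\|_\infty\bigr).
\end{equation}
We also use three standard consequences of the local theory. A bound $\|u\|_\infty\le M$ persists, up to a constant factor, for a time $c/M^2$. If $|u|\le M$ on $[t/2,t]$, then $\|\nabla u(t)\|_\infty\le C(Mt^{-1/2}+M^2)$. If $|u|\le M$ on $[0,t]$, then $\|\nabla u(t)\|_\infty\le C(\|\nabla u(0)\|_\infty+M^2)$.

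\subsection{Weights}

A \emph{weight of scale} $r\ge1$ is a function $w(x)=(1+|x-x_0|^2/r^2)^{-3/4}$. We set
\[
\|f\|_w=\|wf\|_2,\qquad\|f\|_{1,w}=\|f\|_w+\|\nabla f\|_w .
\]
Let $(D_i)_{i\in\mathbb Z^2}$ be a grid of squares of side $\rho\le r$, with centers $x_i$, and let $w_i=w(x_i)$. For a sequence $(a_i)$, put $a_i^*=\sum_j(1+|i-j|)^{-3}a_j$. Then
\begin{equation}\label{conv}
a\mapsto a^*\ \text{ is bounded on $\ell^1(w_i^2)$ and on $\ell^2(w_i^2)$,}
\end{equation}
with absolute constants. By Cauchy--Schwarz, it suffices to check that $\sum_i(1+|i-j|)^{-3}w_i^2\le Cw_j^2$. This is clear if $d=|x_j-x_0|\le4r$, and also for the terms with $|x_i-x_0|\ge d/2$. The other terms add up to at most $C(\rho/d)^3(r/\rho)^2\le C(r/d)^3$. In particular, $e^{t\Delta}$ is uniformly bounded for $\|\cdot\|_w$ when $t\le r^2$.

\subsection{Gaussian estimates}

Standard bounds on Gaussian suprema give, for $R\ge1$,
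\begin{equation}\label{sup}
\PP\bigl(\|K*\xi^R\|_{C^1}>a\bigr)\le CR^2e^{-ca^2}.
\end{equation}
Next let $R=T^{100}\le R'$, and let $w$ have scale $r\le2T^{10}$ and center in $\Box_{R/2}$. Put $e=K*({\bf1}_{\R^2\setminus\Box_R}\xi^{R'})$. By \eqref{K}, the variances of $e(x)$ and $\nabla e(x)$ are bounded, and are $O(R^{-2})$ in $\Box_{3R/4}$. The integral of $w^2$ outside $\Box_{3R/4}$ is at most $Cr^3/R$. So $\EE\|e\|_{1,w}^2\le CT^{-70}$, and since $e$ is Gaussian,
\begin{equation}\label{far}
\PP\bigl(\|e\|_{1,w}>T^{-20}\bigr)\le Ce^{-cT^{30}}.
\end{equation}
If $\xi^{R'}$ is replaced by the periodic extension of a function $\eta\in L^2(\Box_R)$, the same computation and Cauchy--Schwarz give $\|e\|_{1,w}\le CT^{-35}\|\eta\|_2$.

For an event $\mathcal A$, let $d(\xi,\mathcal A)=\inf\{\|\eta\|_2:\xi-\eta\in\mathcal A\}$. Borell's isoperimetric inequality \cite{Bor} implies
\begin{equation}\label{Borell}
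\PP(\mathcal A)\ge1/4\quad\Longrightarrow\quad\PP\bigl(d(\xi,\mathcal A)>a+1\bigr)\le e^{-a^2/2}\qquad(a\ge0).
\end{equation}
We say that $X$ is \emph{$M$-Lipschitz on $\G$} if $|X(\xi)-X(\xi-\eta)|\le M\|\eta\|_2$ whenever $\xi$ and $\xi-\eta$ both belong to $\G$. Suppose also that $\PP(\G)\ge3/4$. Applying \eqref{Borell} to the parts of $\G$ where $X$ is at most, or at least, its median, we get
\begin{equation}\label{conc}
\PP\bigl(\G\cap\{|X-{\rm med}\,X|>(a+1)M\}\bigr)\le2e^{-a^2/2}.
\end{equation}
Consequently,
\begin{equation}\label{var}
\Var X\le CM^2+C\,(\EE|X|^4)^{1/2}\,\PP(\G^c)^{1/2}.
\end{equation}
This last inequality holds trivially when $\PP(\G)<3/4$.

\section{Persistence results on decay and stability}

When two bounded solutions $u$ and $\bar u$ are compared on $[0,t]$, we write
\[
v=u-\bar u,\qquad U=1+\sup_{[0,t]}\bigl(\|u\|_\infty+\|\bar u\|_\infty\bigr).
\]

\begin{definition}
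A bounded solution $\bar u$ is \emph{$(T,S)$-regular} if, for all $t\le T$:
\begin{itemize}
\item[(R1)] $\|\bar u(t)\|_\infty+\lambda\|\nabla\bar u(t)\|_\infty\le S\lambda^{-1-s}$;
\item[(R2)] $\|v(t)\|_w\le S\|v(0)\|_{1,w}$ for every bounded solution $u$ and every weight of scale $r\ge S(1+t)U$.
\end{itemize}
\end{definition}

Note that (R2) requires no smallness of $v$. The next proposition is the core of the paper. We prove it in Sections~\ref{sec:det} and~\ref{sec:proof}.

\begin{proposition}\label{prop:main}
There are $\eps_0>0$ and $T_*$ with the following property. Let $\eps\le\eps_0$, $T\ge T_*$, and
\[
R=T^{100},\qquad\ell=\log T,\qquad S=\exp(\ell^{0.95}).
\]
There is an event $\G_T$, depending on $\xi|_{\Box_R}$, with $\PP(\G_T^c)\le\exp(-\ell^{1.001})$, on which $u^R$ is $(T,S)$-regular and, for $t\le T$,
\begin{equation}\label{size}
\|u^R\|_\infty+\|\tilde u^R\|_\infty\le\eps S\lambda^{-1-s},\qquad
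\|u^R-\tilde u^R\|_\infty\le\eps^2S\lambda^{-1-s'} .
\end{equation}
As maps with values in $L^2(\Box_R)$, $u^R(t)$ and $\tilde u^R(t)$ are $\eps S\lambda^{-s}$-Lipschitz on $\G_T$, and their difference is $\eps^2S\lambda^{-s'}$-Lipschitz on $\G_T$.
\end{proposition}

In the applications, what matters is that $S$ grows more slowly than any power of $T$, while $\PP(\G_T^c)$ decays faster than any power.

\begin{proposition}\label{prop:lim}
The limit $u$ of Theorem~\ref{th:perm} exists and solves \eqref{NSI}. As a function of $\xi$, it commutes with translations. For $T\ge T_*$, $R=T^{100}$, $t\le T$ and $x\in\Box_{R/2}$,
\begin{equation}\label{approx}
\|u(x,t)-u^R(x,t)\|_{L^p(\Omega)}\le C_pT^{-5}.
\end{equation}
The same bound holds for the heat flows, and \eqref{moments} holds.
\end{proposition}

\begin{proof}
Let $R\le R'\le2R$. The noises $\xi^{R'}$ and $\xi^R$ agree on $\Box_R$. By \eqref{sup} and \eqref{far}, outside an event of probability $C\exp(-\ell^{1.001})$ we have $\xi\in\G_T$, both data have $C^1$ norm at most $\ell$, and $\|(u^{R'}-u^R)(0)\|_{1,w}\le2T^{-20}$ for all weights of scale $T^{10}$ centered at integer points of $\Box_{R/2}$. Then (R2) gives $\|(u^{R'}-u^R)(t)\|_w\le CT^{-19}$. Both gradients are $O(T^3)$ by \eqref{Zelik}. By interpolation, $|u^{R'}-u^R|\le CT^{-5}$ on $\Box_{R/2}\times[0,T]$.

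On the exceptional event we use \eqref{Zelik}, \eqref{sup} and H\"older's inequality. Dyadic summation gives \eqref{approx}. The Borel--Cantelli lemma gives the almost sure convergence, together with a bound $|u(x,t)|\le C(\xi,\delta)(1+|x|+t)^\delta$. So we can pass to the limit in \eqref{NSI} using \eqref{F}. The comparison also applies when $\xi^{2R}$ is built from a square with another fixed center and $R$ is large. Hence the limit commutes with translations. The heat flows are treated in the same way. Finally, \eqref{size} and \eqref{approx} with $T=T_*+t$ give \eqref{moments}.
\end{proof}

\section{Asymptotics of the nonlinear term}

In this section $s=1$. For a stationary random field $h$, define
\[
\sn h=\sup\Bigl\{\bigl\|\textstyle\int f\,(h-\EE h)\bigr\|_{L^2(\Omega)}:\ f\in L^1\cap L^2,\ \|f\|_2\le1\Bigr\},
\]
and let $h_n(x)$ be the conditional expectation of $h(x)$ given $\xi|_{x+\Box_n}$. Since $h_n$ has a finite range of dependence,
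\begin{equation}\label{range}
\sn{h_n}\le2n\|h_n(0)\|_{L^2(\Omega)}.
\end{equation}
We apply this to the smoothed stresses
\[
g(\sigma)=e^\Delta(u\otimes u)(\sigma),\qquad g^\circ(\sigma)=e^\Delta(\tilde u\otimes\tilde u)(\sigma).
\]
Wick's formula gives
\begin{equation}\label{wick}
\sn{g^\circ(\sigma)}^2\le C\eps^4\int|\widehat K|^4e^{-4\sigma|k|^2}\dd k\le C\eps^4(1+\sigma)^{-3}.
\end{equation}

\begin{lemma}\label{lem:stress}
For $\sigma\ge0$ and $n\ge1$,
\begin{align}
\sn{g(\sigma)-g_n(\sigma)}+\sn{g^\circ(\sigma)-g^\circ_n(\sigma)}&\le C(1+\sigma)^2n^{-1/4},\label{s1}\\
\sn{g(\sigma)-g^\circ(\sigma)}&\le C\eps^{5/2}(1+\sigma)^{-5/4}.\label{s2}
\end{align}
\end{lemma}

\begin{proof}
Let $T=T_*+n(1+\sigma)$ and $R=T^{100}$, and define $g^R$ from $u^R$. By \eqref{approx}, $\|g-g^R\|_{L^2(\Omega)}\le CT^{-5}$ at points of $\Box_{R/4}$.

Take two noises in $\G_T$ whose difference $\eta$ vanishes in $\Box_n$. Use the weight centered at $0$ with scale $r=3S^2(1+\sigma)$. The periodic extension of $\eta$ has weighted norm at most $C(r/n)^{3/2}\|\eta\|_2$. By \eqref{K} and \eqref{conv}, the difference of the two data obeys the same bound in $\|\cdot\|_{1,w}$. So (R1) and (R2) show that $g^R(0,\sigma)$ changes by at most $CS^2(r/n)^{3/2}\|\eta\|_2$. Apply \eqref{var} conditionally on $\xi|_{\Box_n}$ and take expectations. As $S^5\le CT^{1/4}$, we get
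\[
\|g(0,\sigma)-g_n(0,\sigma)\|_{L^2(\Omega)}\le C(1+\sigma)^2n^{-5/4}.
\]
Now write $g-g_n=\sum_{i\ge0}(g_{2^{i+1}n}-g_{2^in})$ and use \eqref{range} for each term. The argument for $g^\circ$ is the same. This proves \eqref{s1}.

For \eqref{s2}, let $h=g(\sigma)-g^\circ(\sigma)$, $n=((2+\sigma)/\eps)^{20}$ and $T=T_*+n$. By \eqref{s1}, $\sn{h-h_n}\le C\eps^5(1+\sigma)^{-3}$. By the finite range of $h_n$, in $\sn{h_n}$ we may restrict $f$ to be supported in $\Box_n$, at the cost of a constant factor. For such $f$, replace $h_n$ by $h$, and then $h$ by its periodic version $h^R$. The second replacement costs $C\|f\|_1T^{-5}\le Cn^{-4}$. We have
\[
u\otimes u-\tilde u\otimes\tilde u=(u-\tilde u)\otimes u+\tilde u\otimes(u-\tilde u).
\]
So Proposition~\ref{prop:main} shows that $\int fh^R$ is $C\eps^3S^2(1+\sigma)^{-3/2}$-Lipschitz on $\G_T$. Since $S^2\le C((2+\sigma)/\eps)^{1/5}$, \eqref{var} gives the result.
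\end{proof}

\begin{lemma}\label{lem:profile}
Let $\Sigma=\int_0^\infty g(\sigma)\dd\sigma$. As $t\to\infty$,
\[
\bigl\|u(x,t)-\tilde u(x,t)+F(t)*\Sigma(x)\bigr\|_{L^2(\Omega)}=o(t^{-1}).
\]
\end{lemma}

\begin{proof}
By \eqref{moments}, $\Sigma$ is well defined, and the times $\sigma\in[t/2,t]$ contribute $O(t^{-3/2+\delta})$ to \eqref{NSI}. The rest of the integral is $\int_0^{t/2}F(t-1-\sigma)*g(\sigma)\dd\sigma$. Since $\int F=0$, its distance to $F(t)*\Sigma$ in $L^2(\Omega)$ is at most
\[
C\int_0^{t/2}\|F(t-1-\sigma)-F(t)\|_2\,\sn{g(\sigma)}\dd\sigma+C\|F(t)\|_2\int_{t/2}^\infty\sn{g(\sigma)}\dd\sigma .
\]
The function $\sn{g(\sigma)}$ is integrable, by \eqref{wick} and \eqref{s2}. Also $\|F(t)\|_2=C/t$, and $t\|F(t-1-\sigma)-F(t)\|_2\to0$ for fixed $\sigma$. We conclude by dominated convergence.
\end{proof}

\section{Proof of Theorem~\ref{th:perm}, Theorem~\ref{th:final} and Theorem~\ref{th:gauss}}

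\begin{proof}[Proof of Theorem~\ref{th:perm}]
After Proposition~\ref{prop:lim}, only the last assertion remains. It follows from \eqref{moments}, because $s'>s$ when $s<1$, and from
$\EE|\tilde u(x,t)|^2=(2\pi)^{-2}\eps^2\int|\widehat K|^2e^{-2t|k|^2}\dd k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gauss}]
The field $\Sigma^{n,\tau}=\int_0^\tau g_n(\sigma)\dd\sigma$ is stationary and has all moments. Jointly with $\xi$, it has a finite range of dependence. For test functions in $L^1\cap L^2$, consider
\[
t^{-1/2}\int\varphi_0(y/\sqrt t)\,\xi(\dd y),\qquad t^{-1/2}\int\varphi(y/\sqrt t)(\Sigma^{n,\tau}-\EE\Sigma^{n,\tau})\dd y .
\]
By the central limit theorem for finitely dependent fields, these variables converge jointly in law, with their covariances, to the integrals of the test functions against a vector-valued Gaussian white noise. Lemma~\ref{lem:stress} shows that $\sn{\Sigma-\Sigma^{n,\tau}}\to0$ when first $n\to\infty$ and then $\tau\to\infty$. This approximation is uniform in $t$, so the same convergence holds for $\Sigma$.

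Let $\zeta_0,\zeta_1,\zeta_2$ be the limits associated with $\xi$, $\Sigma_{11}-\Sigma_{22}$ and $2\Sigma_{12}$. The last two fields are the real and imaginary parts of $e^\Delta z$. The heat kernel has squared $L^2$ norm $1/(8\pi t)$. Hence the limit $\mathcal V$ exists, and is the variance per unit area of $\zeta_1+i\zeta_2$.

We now use Lemma~\ref{lem:profile}. The term $tF(t)*\Sigma(\sqrt t\,x)$ corresponds to the test function $F(x-\cdot,1)$, and $F$ annihilates multiples of the identity matrix. The term $t\,\tilde u(\sqrt t\,x,t)$ corresponds to $\varphi_t(x-\cdot)$, where $\widehat\varphi_t=i\eps k^\perp m(k/\sqrt t)e^{-|k|^2}$. This converges in $L^2$ as $t\to\infty$. The theorem follows, with convergence of the covariances.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:final}]
If $\vartheta$ is the polar angle of $k$, the symbol of $F$ gives
\[
\widehat{\mathcal U}=ik^\perp e^{-|k|^2}\Bigl(\eps m(0)\widehat\zeta_0+\tfrac12\sin(2\vartheta)\,\widehat\zeta_1-\tfrac12\cos(2\vartheta)\,\widehat\zeta_2\Bigr).
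\]
In $\EE|\mathcal U(x)|^2$, all the cross terms vanish after integration in $\vartheta$. Since $(2\pi)^{-2}\int|k|^2e^{-2|k|^2}\dd k=1/(16\pi)$, we obtain \eqref{law}.

Let $\mathcal V^\circ$ be the analogue of $\mathcal V$ for the heat flow. By \eqref{s2}, the square roots of $\mathcal V$ and $\mathcal V^\circ$ differ by $O(\eps^{5/2})$. The Hermitian covariance of $\tilde u_1+i\tilde u_2$ at times $t,t'$ is the real function $c_{t+t'}$ with Fourier transform $\eps^2|\widehat K|^2e^{-(t+t')|k|^2}$. Wick's formula and Plancherel's identity give
\[
\mathcal V^\circ=2\int_0^\infty\!\!\int_0^\infty\|c_{t+t'}\|_2^2\dd t\dd t'=\frac{2\eps^4}{(2\pi)^2}\int\frac{|\widehat K|^4}{4|k|^4}\dd k .
\]
This proves \eqref{Vexp}.
\end{proof}

\section{Large perturbations of a bounded flow}\label{sec:det}

This section is deterministic and its constants are absolute. Let $u,\bar u$ be bounded solutions. Their difference satisfies
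\[
\partial_tv-\Delta v+u\cdot\nabla v+v\cdot\nabla\bar u+\nabla q=0,
\]
where $q$ is given by Riesz transforms of $u\otimes u-\bar u\otimes\bar u$. For a cut-off function or a weight $\chi$,
\begin{equation}\label{en}
\frac12\frac{\dd}{\dd t}\|\chi v\|_2^2+\|\nabla(\chi v)\|_2^2=-\int\chi^2(v\cdot\nabla\bar u)\cdot v+\mathcal R,
\end{equation}
with $\mathcal R=\int(|\nabla\chi|^2+\chi\,u\cdot\nabla\chi)|v|^2+\int q\,v\cdot\nabla\chi^2$.

Take a grid $(D_i)$ of side $\rho\ge1$ and let $G_i=\|(1+|u|+|\bar u|)v\|_{L^2(D_i)}$. The Riesz transforms are bounded on $L^2$, and the gradient of the pressure kernel is $O(|x|^{-3})$. So $\|q-c_i\|_{L^2(3D_i)}\le CG_i^*$ for suitable constants $c_i$. Let $\chi_i$ be the square of a standard cut-off, equal to $1$ on $D_i$ and supported in $3D_i$. Then
\begin{equation}\label{R1}
|\mathcal R|\le C\rho^{-1}G_i^*\,\|\chi_iv\|_2\qquad\text{for }\chi=\chi_i .
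\end{equation}
Next let $w$ have scale $r$, and let $0\le\chi_0\le1$ with $|\nabla\chi_0|\le C/r$. Decomposing $\chi^2$ in the pressure term by a partition of unity of scale $r$, and using \eqref{conv}, we get
\begin{equation}\label{R2}
|\mathcal R|\le CUr^{-1}\|v\|_w^2\qquad\text{for }\chi=\chi_0w .
\end{equation}
For $\chi=w$, integrate by parts in \eqref{en} and use $v\cdot\nabla v=(\curl v)v^\perp+\nabla|v|^2/2$. This gives
\begin{equation}\label{en1}
\frac{\dd}{\dd t}\|v\|_w^2+\|\nabla v\|_w^2\le\frac{CU}r\|v\|_w^2+2\|\bar u\|_\infty\int w^2|\curl v|\,|v|,
\end{equation}
and therefore
\begin{equation}\label{en2}
\frac{\dd}{\dd t}\|v\|_w^2+\frac12\|\nabla v\|_w^2\le C\Bigl(\frac Ur+\|\bar u\|_\infty^2\Bigr)\|v\|_w^2 .
\end{equation}

For $D\subset\R^2$, let $\Gamma_D(t)$ be the least nonnegative number such that
\[
\int|\nabla\bar u(t)|\,|\phi|^2\le\tfrac12\|\nabla\phi\|_2^2+\Gamma_D(t)\|\phi\|_2^2
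\]
for all $\phi\in H^1(\R^2)$ supported in $D$. Gronwall's lemma bounds the growth of $v$ in terms of $\int\Gamma_{\R^2}\dd t$. The next lemma takes the supremum in space outside the time integral. The difficulty is that a large perturbation can travel quickly between regions of strong strain. We overcome it by showing that $v$ gains little energy where it is very large.

\begin{lemma}\label{lem:large}
Let $L$ exceed an absolute constant, $\rho\ge L^{20}$ and $0\le\tau\le\tau'\le L$. Assume that $\|\curl\bar u(0)\|_\infty\le L$, that $|\bar u|\le L$ on $[\tau,\tau']$, and that
\[
\int_\tau^{\tau'}\Gamma_D\dd t\le\log L\qquad\text{for every square $D$ of side $3\rho$.}
\]
Then, for every weight of scale $r\ge\max(\rho,(1+\tau')U)$,
\[
\sup_{[\tau,\tau']}\|v\|_w\le CL^8\bigl(\|v(\tau)\|_w+\|\curl v(0)\|_w\bigr).
\]
\end{lemma}

\begin{proof}
Call $Y$ the left-hand side, and set $Y_0=\|v(\tau)\|_w$, $H=\|\curl v(0)\|_w$. The function $\varpi=(|\curl u|-L)_+$ is a subsolution of the vorticity equation, and $\varpi(0)\le|\curl v(0)|$. Testing with $w^2\varpi$ gives $\|\varpi(t)\|_w\le CH$ for $t\le\tau'$. By the maximum principle for $\curl\bar u$,
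\begin{equation}\label{curlv}
|\curl v|\le2L+\varpi .
\end{equation}
On the grid of side $\rho$, set $y_i=\|v\|_{L^2(D_i)}$ and $h_i=\|\varpi\|_{L^2(D_i)}$. Introduce the truncated energy
\[
N^2=\sup_{[\tau,\tau']}\sum_iw_i^2\min(y_i,\nu)^2,\qquad\nu=L^3\rho .
\]

We first bound $Y$ by $N$, using \eqref{en1}. On squares where $y_i\le\nu$, we write $2L|\curl v||v|\le|\nabla v|^2+2L^2|v|^2$. On the others, \eqref{curlv} gives
\[
2L\int_{D_i}|\curl v||v|\le4L^2\rho\,y_i+2Lh_iy_i\le5L^{-1}y_i^2+L^3h_i^2 .
\]
The time interval has length at most $L$, so Gronwall's lemma yields
\begin{equation}\label{YN}
Y^2\le C(Y_0^2+L^3N^2+L^4H^2).
\end{equation}

We now bound $N$. By \eqref{en}, \eqref{R1} and the assumption on $\Gamma_D$,
\[
y_i(t)\le CL\Bigl(y_i^*(\tau)+\rho^{-1}\int_\tau^{\tau'}G_i^*\dd\sigma\Bigr),\qquad G_i\le3Ly_i+\|v\|_{L^4(D_i)}^2 .
\]
Cut $D_i$ into squares $D'$ of side comparable to $\sqrt\rho$. Ladyzhenskaya's inequality and the local div-curl estimate give
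\[
\|v\|_{L^4(D')}^4\le C\|v\|_{L^2(2D')}^2\bigl(\|\curl v\|_{L^2(2D')}^2+\rho^{-1}\|v\|_{L^2(2D')}^2\bigr).
\]
Using \eqref{curlv} and summing over $D'$, we find
\[
G_i\le Cy_i^*\bigl(L\rho^{1/2}+h_i^*+\rho^{-1/2}y_i^*\bigr).
\]
Separate the linear terms from the quadratic ones and apply \eqref{conv}. We get $y_i(t)\le a_i+a_i'$, where
\[
\sum w_i^2a_i^2\le C(L^2Y_0^2+L^6\rho^{-1}Y^2),\qquad\sum w_i^2a_i'\le CL^2\rho^{-1}(YH+\rho^{-1/2}Y^2).
\]
Since $\min(a+a',\nu)^2\le2a^2+2\nu a'$, it follows that
\[
N^2\le C(L^2Y_0^2+L^5YH+L^6\rho^{-1/2}Y^2).
\]
Insert this in \eqref{YN}. The term $CL^9\rho^{-1/2}Y^2\le CL^{-1}Y^2$ can be absorbed, and the lemma follows.
\end{proof}

We also need a localized Duhamel estimate. Write $\langle f\rangle_\mu=\sup_x\|f\|_{L^2(B(x,\sqrt\mu))}$.

\begin{lemma}\label{lem:duh}
Let $0\le\chi\le1$ with $|\nabla\chi|\le C/\rho$, and let $w$ have scale at least $\rho$. Let $t,\tau\ge0$ with $t+\tau\le\rho^2$. Set $f=(|u|+|\bar u|){\bf1}_{\supp\chi}$ and $\mu=t+\tau-\sigma$. Then
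\[
\|\chi e^{\tau\Delta}v(t)\|_w\le\|e^{(t+\tau)\Delta}v(0)\|_w+C\int_0^t\frac{\langle f(\sigma)\rangle_\mu}{\mu}\|\chi v(\sigma)\|_w\dd\sigma+\frac{CUt^{3/4}}{\sqrt\rho}\sup_{[0,t]}\|v\|_w .
\]
\end{lemma}

\begin{proof}
Subtract the two integral equations, and use $\chi(x)\le\chi(y)+C\min(1,|x-y|/\rho)$ in the convolution. For the first term, take a grid of side $\sqrt\mu$ and let $a_i=\|\chi v\|_{L^2(D_i)}$. By \eqref{F} and Cauchy--Schwarz, the $L^2(D_i)$ norm of $|F(\mu)|*(f\chi|v|)$ is at most $C\mu^{-1}\langle f\rangle_\mu a_i^*$. Now apply \eqref{conv}.

The second term has the kernel $|F(x,\mu)|\min(1,|x|/\rho)$. Its part in $|x|\le\rho$ has $L^1$ norm at most $C\rho^{-1}\log(2+\rho/\sqrt\mu)$. By \eqref{conv}, the other part has operator norm at most $C/\rho$ for $\|\cdot\|_w$. Both are bounded by $C\rho^{-1/2}\mu^{-1/4}$. It remains to integrate in $\sigma$.
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:proof}

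Put $b=10^{-3}$. Step~3 below provides a number $0<\kappa\le s/50$ that depends only on $s$. Steps~2 and~4 involve absolute constants $N_0,C_1\ge1$. We fix
\[
\theta\ge100/\kappa\quad\text{with}\quad\theta^b\ge2N_0C_1,\qquad\gamma=b/(5\theta^2).
\]
The induction hypothesis is
\begin{center}
$\mathsf H(T)$:\quad with probability at least $1-T^{-500\theta}$, $u^{T^{100}}$ is $(T,T^\gamma)$-regular.
\end{center}
We will prove the following.

\medskip\noindent
{\bf Claim.} \emph{There is $T_*$, independent of $\eps\le1$, with this property. If $T\ge T_*$ and $\mathsf H(T')$ holds for $\log T\le T'\le T/2$, then the conclusion of Proposition~\ref{prop:main} holds for $T$.}

\medskip
Let us see why this is enough. For large $T_*$, that conclusion implies $\mathsf H(T)$. Now fix $T_*$ large. If a datum is small enough in $C^1$, its solution satisfies (R1) on $[0,T_*]$ with $S=1$. By \eqref{en2}, it then satisfies (R2) with a constant that depends only on $s$. So \eqref{sup} shows that $\mathsf H(T)$ holds for $\log T_*\le T\le T_*$ when $\eps$ is small. The Claim, applied on successive dyadic intervals, gives the proposition.

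From now on $T$ is large, $\ell=\log T$, $R=T^{100}$, $u=u^R$ and $\omega=\curl u$.

\subsection*{Step 1. Scales and reference flows}

Define $t_0<\dots<t_J$ by
\[
t_J=T/2,\qquad t_{j+1}=t_j^\theta,\qquad\ell^\theta\le t_0<\ell^{\theta^2}.
\]
Set $t_{-1}=0$ and $\Lambda_j=t_j^{1/\theta}$. Note that
\[
\theta^J\le\ell,\qquad\ell\le\Lambda_j,\qquad t_j^{\gamma\theta}\le\Lambda_j^{1/2},\qquad t_0^{5\gamma}\le\ell^b .
\]
At level $j$ we tile the plane by \emph{blocks} $B$, of side between $t_j^{100}/8$ and $t_j^{100}/4$. We cut them into \emph{cells} $Q$, of side $r_j\in[t_j^{10},2t_j^{10}]$. All the sides have the form $2^{-n}R$, so the tilings are $R$-periodic. Let $\widehat B$ be the square of side $t_j^{100}$ concentric with $B$. Let $w_Q$ be the weight of scale $r_j$ centered at the center $x_Q$ of $Q$.

The restriction of $\xi^R$ to $\widehat B$ is a white noise. We call $B$ \emph{good} if this noise, suitably translated, belongs to the event given by $\mathsf H(t_j)$, and \emph{bad} otherwise. Let $d_B$ be its distance to that event. Choose $\eta_B\in L^2(\widehat B)$ such that $\|\eta_B\|_2\le d_B+1$ and $\xi^R|_{\widehat B}-\eta_B$ belongs to the event. For a good block we take $\eta_B=0$. The periodization of the modified noise generates a $(t_j,t_j^\gamma)$-regular solution. For each cell $Q\subset B$, we denote this solution by $\bar u_Q$ and set $v_Q=u-\bar u_Q$. Thus
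\begin{equation}\label{data}
v_Q(0)=\eps K*\eta_B+e_B,
\end{equation}
where $\eta_B$ is extended by zero and $e_B$ has its source outside $\widehat B$.

There are only polynomially many cells modulo $R$. By \eqref{sup}, \eqref{far} and \eqref{Borell}, outside an event of probability $\exp(-\ell^{1+3b})$ we have, at all levels and for all $Q\subset B$,
\begin{equation}\label{ev1}
\|K*\xi^R\|_{C^1}\le\ell^{1/2+2b},\qquad d_B\le\ell,\qquad\|e_B\|_{1,w_Q}\le t_j^{-10}.
\end{equation}
On this event $\|u(t)\|_\infty\le C\ell^2(1+t)$ by \eqref{Zelik}, so $U\le t_j^2$ on $[0,t_j]$. Therefore (R2) applies with the weight $w_Q$. Together with \eqref{data} and \eqref{K}, it gives
\begin{equation}\label{rough}
\sup_{[0,t_j]}\|v_Q\|_{w_Q}\le C\ell\,t_j^\gamma,\qquad
\|e^{t\Delta}v_Q(0)\|_{w_Q}\le C\ell\,t^{-s/2}+Ct_j^{-10}\quad(t\le r_j^2).
\end{equation}
The first bound is at most $\Lambda_j^2$, for cells of level $j$ and also for cells of level $j+1$. It is far too weak to show that $v_Q$ dies out. In Steps~2--4 we replace it by a bound slightly larger than $\sqrt\ell$.

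\subsection*{Step 2. An energy budget}

Define random variables recursively. At level $0$, let
\[
X_B=\ell^b(1+d_B^2)\,{\bf1}_{\{B\text{ bad}\}}.
\]
For blocks $B'$ of level $j$ and $B$ of level $j+1$, let
\[
W_{B'}=X_{B'}{\bf1}_{\{X_{B'}>(\log t_j)^{2-b}\}},\qquad
X_B=C_1{\bf1}_{\{B\text{ bad}\}}\sum_{B'\cap\widehat B\ne\emptyset}W_{B'} .
\]
Each $X_B$ depends only on the noise in $2\widehat B$. So the blocks of a given level, counted modulo $R$, split into $N_0$ families, in each of which these variables are independent.

Let $\beta_j=\frac1{16}\ell^{-b}(2N_0C_1)^{-j}$. Then $\beta_j\ge\ell^{-3b}$. We claim that
\begin{equation}\label{expmom}
\EE e^{2\beta_jX_B}\le3\qquad\text{at level }j .
\end{equation}
For $j=0$, this follows from \eqref{Borell}, $\mathsf H(t_0)$ and Cauchy--Schwarz. Suppose that it holds at level $j$. If $W_{B'}\ne0$, then $B'$ is bad and $X_{B'}$ exceeds the threshold. Using each fact in turn, we get $\EE e^{\beta_jW_{B'}}\le1+p_j$, with
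\[
p_j=\min\bigl\{2t_j^{-250\theta},\ 3\exp\bigl(-\beta_j(\log t_j)^{2-b}\bigr)\bigr\}.
\]
For a sum over $n$ blocks that are distinct modulo $R$, H\"older's inequality then gives
\begin{equation}\label{holder}
\EE\exp\Bigl(\frac{\beta_j}{N_0}\sum W_{B'}\Bigr)\le(1+p_j)^n .
\end{equation}
At most $t_j^{200\theta}$ blocks of level $j$ meet $\widehat B$. So \eqref{expmom} holds at level $j+1$.

Set
\[
\mathcal E=\ell^{1+6b},\qquad\rho=\exp(\ell^{0.78}).
\]
Outside an event of probability $\exp(-c\ell^{1+3b})$, the following three statements hold:
\begin{align}
&X_B\le\mathcal E&&\text{at all levels};\label{X1}\\
&X_B=0&&\text{if }\log t_j\ge\ell^{0.52};\label{X2}\\
&\textstyle\sum_{B\cap D\ne\emptyset}X_B\le\mathcal E&&\text{if $\log t_j\ge\ell^{0.4}$ and $D$ is a square of side $6\rho$}.\label{X3}
\end{align}
The first follows from \eqref{expmom} and a union bound. It implies the second, since $(\log t_{j-1})^{2-b}>\mathcal E$ in that range. For the third, we may therefore assume that $\log t_j<\ell^{0.52}$. The sum is then at most $C\sum W_{B'}$, taken over at most $C\rho^2$ blocks of level $j-1$. As $p_{j-1}\le\exp(-\ell^{0.79})$, the right-hand side of \eqref{holder} is at most $2$. Markov's inequality and a union bound give \eqref{X3}.

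Let $\G'$ be the event on which \eqref{ev1} and \eqref{X1}--\eqref{X3} hold. Its complement has probability at most $\exp(-\ell^{1+2b})$. Steps~3--6 are deterministic arguments on $\G'$.

\subsection*{Step 3. Extinction of moderate energies}

Let $Q$ be a cell of level $j$. We show that
\begin{equation}\label{extinct}
\sup_{[t_{j-1},t_j]}\|v_Q\|_{w_Q}^2\le2(\log t_j)^{2-b}
\quad\Longrightarrow\quad
\sup_{[t_j^{1/2},\,t_j]}\|v_Q\|_{L^2(3Q)}\le t_j^{-\kappa}.
\end{equation}
The argument is a localized Fourier splitting. We drop the subscript $Q$.

Let $\chi$ be a cut-off of scale $r_j$ supported in $7Q$, and put $\phi=\chi wv$. Assume that $\|v\|_{L^2(\supp\chi)}\le A$ on $[t',t_j]$, where $t'\ge1$ and $1\le A\le\log t_j$. Let $t''=t't_j^{1/10}$. We claim that, for an absolute constant $c_0\in(0,1/2)$,
\begin{equation}\label{barrier}
\|\phi(t)\|_2<\psi(t):=2A(t/t'')^{-c_0/A}+t_j^{-s/40}\qquad(t'\le t\le t_j).
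\end{equation}
Suppose not, and let $t$ be the first time of equality. Then $t>t''$. Apply Lemma~\ref{lem:duh} with $\tau=NAt$, where $N$ is a large absolute constant, and use $|u|+|\bar u|\le2|\bar u|+|v|$. By (R1) and \eqref{rough}:
\begin{itemize}
\item the datum, the part $2|\bar u|$ and the last term contribute at most $\Lambda_j^4t^{-s/2}$;
\item the part $|v|$, for $\sigma<t'$, contributes at most $C\Lambda_j^4t'/t$;
\item the part $|v|$, for $\sigma>t'$, contributes at most $CA\tau^{-1}\int_0^t\psi\le C\psi(t)/N$, with an absolute $C$.
\end{itemize}
The first two contributions are $O(\Lambda_j^4t_j^{-s/20})=o(\psi(t))$. Commuting $\chi w$ with $e^{\tau\Delta}$ costs $C\sqrt\tau\,r_j^{-1}\|v\|_w=o(\psi(t))$. So, for $N$ large, $\|e^{\tau\Delta}\phi(t)\|_2\le\frac12\|\phi(t)\|_2$. Since $\|\phi-e^{\tau\Delta}\phi\|_2\le\sqrt\tau\|\nabla\phi\|_2$, we get
\[
\|\nabla\phi(t)\|_2^2\ge\frac{\psi(t)^2}{4NAt}.
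\]
On the other hand, \eqref{en}, \eqref{R2} and an integration by parts give
\[
\frac{\dd}{\dd t}\|\phi\|_2^2+\|\nabla\phi\|_2^2\le C\Lambda_j^2t^{-1-s}\|\phi\|_2^2+t_j^{-7}=o\Bigl(\frac{\psi(t)^2}{At}\Bigr).
\]
Hence $\frac{\dd}{\dd t}\|\phi\|_2\le-\psi/(16NAt)$ at time $t$, while $\psi'\ge-c_0\psi/(At)$. For $c_0=1/(32N)$ this contradicts the choice of $t$. So \eqref{barrier} holds.

We use \eqref{barrier} twice. First take $t'=t_j^{1/10}$, $A=C(\log t_j)^{1-b/2}$ and $\chi=1$ on $5Q$. Since $A\exp(-c_0\log t_j/(10A))\to0$, we find $\|v\|_{L^2(5Q)}\le1$ for $t\ge t_j^{3/10}$. Then take $t'=t_j^{3/10}$, $A=1$, and $\chi=1$ on $3Q$ with support in $5Q$. This gives \eqref{extinct}, with $\kappa=\min(c_0,s)/50$.

\subsection*{Step 4. The budget controls the energy}

We construct, by induction on $j$, numbers $V_Q\ge0$ such that
\begin{equation}\label{budget}
\sup_{[t_{j-1},t_j]}\|v_Q\|_{w_Q}^2+\int_{t_{j-1}}^{t_j}\|\nabla v_Q\|_{w_Q}^2\dd t\le V_Q+t_j^{-\kappa/\theta},
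\qquad\sum_{Q\subset B}V_Q\le X_B .
\end{equation}
By (R1), (R2) and \eqref{en2}, the left-hand side of the first inequality is always at most $Ct_j^{4\gamma}(\|K*\eta_B\|_{1,w_Q}^2+t_j^{-20})$. If $B$ is good, we can therefore take $V_Q=0$. If $j=0$, we take $V_Q=Ct_0^{4\gamma}\|K*\eta_B\|_{1,w_Q}^2$ and use $\sum_Qw_Q^2\le C$.

Assume \eqref{budget} at level $j$. Call a cell $Q$ of that level \emph{active} if $V_Q>(\log t_j)^{2-b}$, and \emph{quiet} otherwise. Quiet cells satisfy the conclusion of \eqref{extinct}. The sum of $V_Q$ over the active cells of a block $B'$ is at most $W_{B'}$.

Let $P$ be a cell in a bad block $B$ of level $j+1$, and write $\Lambda=\Lambda_j$. We estimate $w_Pv_P(t_j)$ on three regions.

\smallskip
\emph{Quiet cells.} Take a cut-off $\chi$ of scale $r_j$, equal to $1$ on all the quiet cells $Q$ and supported in the union of their triples. Apply Lemma~\ref{lem:duh} to $v_P$, with $w=w_P$, $t=t_j$ and $\tau=0$. On $3Q$ we have $|u|+|\bar u_P|\le2\Lambda\lambda^{-1-s}+|v_Q|$. We bound $v_Q$ by \eqref{rough} for $\sigma\le t_j^{1/2}$, by $t_j^2$ in $L^\infty$ for $t_j-\sigma\le t_j^{-10}$, and by \eqref{extinct} in between. This gives
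\[
\int_0^{t_j}\frac{\langle f\rangle_\mu}\mu\dd\sigma\le C\bigl(\Lambda t_j^{-s/2}\log t_j+\Lambda^2t_j^{-1/2}+t_j^{-3}+t_j^{-\kappa}\log t_j\bigr).
\]
With \eqref{rough} for $P$, we obtain $\|\chi v_P(t_j)\|_{w_P}\le\Lambda^5t_j^{-\kappa}$.

\smallskip
\emph{Active cells that meet $\widehat B$.} Their number is at most $\sum W_{B'}\le X_B\le\mathcal E$. On such a cell, write $v_P=v_Q+v'$, where $v'=\bar u_Q-\bar u_P$. We have $w_P(x_Q)w_Q\le Cw_P$ everywhere. So \eqref{rough}, applied to $P$ and to $Q$, gives
\[
w_P(x_Q)\sup_{[0,t_j]}\|v'\|_{w_Q}\le C\Lambda^2,\qquad w_P(x_Q)\|e^{t_j\Delta}v'(0)\|_{w_Q}\le C\ell\,t_j^{-s/2}.
\]
Both $\bar u_Q$ and $\bar u_P$ are bounded by $\Lambda\lambda^{-1-s}$. Lemma~\ref{lem:duh} for this pair, with $\chi=1$, yields $w_P(x_Q)\|v'(t_j)\|_{w_Q}\le\Lambda^4t_j^{-s/2}$. Hence
\[
\int_Qw_P^2|v_P(t_j)|^2\le Cw_P(x_Q)^2V_Q+C\Lambda^8t_j^{-s}.
\]

\smallskip
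\emph{The complement of $\widehat B$.} Here $|v_P|\le t_j^2$, and the integral of $w_P^2$ is at most $Ct_{j+1}^{-70}$.

\smallskip
Adding the three contributions, and recalling that $\theta\ge100/\kappa$, we find
\[
\|v_P(t_j)\|_{w_P}^2\le C\sum_{Q\text{ active},\ Q\cap\widehat B\ne\emptyset}w_P(x_Q)^2V_Q+o(t_j^{-\kappa}),
\]
with an absolute $C$. Moreover, $\int_{t_j}^{t_{j+1}}\|\bar u_P\|_\infty^2\le C\Lambda^2t_j^{-s}\le1$. By \eqref{en2}, the first inequality in \eqref{budget} holds for $P$, with $V_P$ an absolute multiple of the last sum. Since $\sum_Pw_P^2\le C$, the second inequality holds for an absolute constant $C_1$. This completes the induction.

\subsection*{Step 5. Bounds on the vorticity}

The fundamental solution of $\partial_t+u\cdot\nabla-\Delta$ between times $\sigma$ and $t$ is a probability density. It is bounded by $C/(t-\sigma)$, with $C$ independent of the divergence-free field $u$; this is Nash's estimate \cite{Nas,CL}. Its $L^2$ norm is therefore at most $C(t-\sigma)^{-1/2}$.

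Let $2\le t\le T/2$ and $\sigma\in[t/4,t/2]$. Define $j$ by $t_{j-1}<\sigma\le t_j$, and let $Q=Q(x,\sigma)$ be the cell of level $j$ that contains $x$. By (R1), at time $\sigma$,
\begin{equation}\label{ref}
\lambda\|\bar u_Q\|_\infty+\lambda^2\|\nabla\bar u_Q\|_\infty\le
\begin{cases}\ell^b&\text{if }j=0,\\ \sigma^{-s/4}&\text{if }j\ge1.\end{cases}
\end{equation}
Up to time $t$, the drift moves particles by at most $Ct_j^3$. So the mass of the fundamental solution outside $B(x,r_j)$ is at most $Ce^{-cr_j^2/t_j}$. Inside this ball, write $\omega(\sigma)=\curl\bar u_Q+\curl v_Q$. Averaging over $\sigma$, we get
\begin{equation}\label{om}
t|\omega(x,t)|\le C\ell^b+C\mathcal D(x,t)^{1/2},\qquad
\mathcal D(x,t)=\int_{t/4}^{t/2}\|\nabla v_Q(\sigma)\|_{w_Q}^2\dd\sigma .
\end{equation}
If $t>4t_0$, then $\ell^b$ can be replaced by $t^{-s/4}$. The integral $\mathcal D$ involves at most two levels. Set
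\[
\tau_1=4\exp(\ell^{0.4}),\qquad\tau_2=4\exp(\ell^{0.52}),\qquad\kappa'=\kappa/(2\theta).
\]
We draw three consequences.

First, \eqref{budget} and \eqref{X1} give $\mathcal D\le C\mathcal E$. Using the maximum principle for $t\le2$, we obtain
\begin{equation}\label{om1}
\|\omega(t)\|_\infty\le C\mathcal E^{1/2}\lambda^{-2}\qquad(t\le T/2).
\end{equation}

Second, let $D$ be a square of side $6\rho$. The cells with $V_Q\le1$ contribute at most $4$ to $\mathcal D(x,t)$. For the other cells that meet $D$, we bound the supremum by the sum. By \eqref{budget} and \eqref{X3},
\[
\int_{\tau_1}^{\tau_2}\sup_{x\in D}\mathcal D(x,t)\,\frac{\dd t}t\le C(\log\tau_2+J\mathcal E).
\]
Since $J\le\log\ell$, Cauchy--Schwarz gives
\begin{equation}\label{om2}
\int_{\tau_1}^{\tau_2}\|\omega(t)\|_{L^\infty(D)}\dd t\le C\ell^{0.52+b}+C\ell^{0.26}(J\mathcal E)^{1/2}\le\ell^{0.765}.
\end{equation}

Third, for $t\ge\tau_2$ all the relevant $V_Q$ vanish, by \eqref{X2}. Then \eqref{budget}, \eqref{ref} and \eqref{om} give $t\|\omega(t)\|_\infty+\langle u(t)\rangle_t\le Ct^{-\kappa'}$. The local div-curl estimate on balls of radius $\sqrt t$ yields
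\begin{equation}\label{late}
\|u(t)\|_\infty\le Ct^{-1/2-\kappa'}\qquad(\tau_2\le t\le T).
\end{equation}
Here the local existence theory was used to pass from $T/2$ to $T$.

\subsection*{Step 6. Stability}

We prove that $u$ satisfies (R2) with $S_1=\exp(\ell^{0.91})$. In this step $u$ is the reference flow, and $\Gamma_D$ is defined with $\nabla u$.

Fix $t\le\tau_2$ and tile the plane by squares $D'$ of side $\ell\lambda$. By \eqref{budget}, \eqref{X1} and \eqref{ref}, $\|u\|_{L^2(2D')}\le\ell^2$. Let $M=1+\lambda^2\|\omega\|_{L^\infty(2D')}$. Then $M\le\ell$ by \eqref{om1}. Take $p=1+3/b$, with conjugate exponent $p'$. The interior Calder\'on--Zygmund estimate gives
\[
\|\nabla u\|_{L^p(D')}\le C(\ell\lambda)^{2/p}\lambda^{-2}M,\qquad\text{hence}\qquad\|\nabla u\|_{L^p(D')}^{p'}\le C\ell^b\lambda^{-2}M .
\]
On $D'$ we have $\|\phi\|_{2p'}^2\le C\|\phi\|_2^{2/p'}(\|\nabla\phi\|_2+\lambda^{-1}\|\phi\|_2)^{2/p}$. Apply the inequalities of H\"older and Young, and sum over $D'$. If $D$ is a square of side $3\rho$, or the whole plane, we get
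\[
\Gamma_D(t)\le C\ell^b\bigl(\lambda^{-2}+\|\omega(t)\|_{L^\infty(2D)}\bigr).
\]
We now consider three time intervals.
\begin{itemize}
\item On $[0,\tau_1]$, \eqref{om1} gives $\int\Gamma_{\R^2}\le C\ell^{b+0.4}\mathcal E^{1/2}=C\ell^{0.904}$. By \eqref{en} and \eqref{R2}, the weighted norm of a perturbation grows by a factor of at most $C\exp(C\ell^{0.904})$.
\item On $[\tau_1,\tau_2]$, \eqref{om2} gives $\int\Gamma_D\le\ell^{0.77}$ for squares of side $3\rho$. So Lemma~\ref{lem:large} applies with $L=\exp(\ell^{0.77})$.
\item On $[\tau_2,T]$, \eqref{late} gives $\int\|u\|_\infty^2\le1$. By \eqref{en2}, the growth factor is bounded.
\end{itemize}
The product of the three factors is at most $S_1$. This proves (R2).

\subsection*{Step 7. The sharp decay rate}

It remains to improve the exponent in \eqref{late}. Take two noises in $\G'$ that differ by $\eta\in L^2(\Box_R)$, and let $v$ be the difference of the two solutions. In this step, $L^2$ norms are taken on $\Box_R$. For $t\le T$, \eqref{K} gives
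\[
\|\tilde v(t)\|_2+\lambda\|\tilde v(t)\|_\infty\le C\eps\lambda^{-s}\|\eta\|_2 .
\]
For a periodic tensor $G$ and $\mu\le T$, \eqref{F} gives
\begin{equation}\label{Fper}
\|F(\mu)*G\|_2\le\frac{C\|G\|_2}{\sqrt\mu},\qquad
\|F(\mu)*G\|_\infty\le C\min\Bigl(\frac{\|G\|_2}\mu,\frac{\|G\|_\infty}{\sqrt\mu}\Bigr).
\end{equation}

Letting $r\to\infty$ in (R2), we get $\|v(t)\|_2\le CS_1\eps\|\eta\|_2$. Let $\mathcal N=\sup_{t\le T}\lambda^s\|v(t)\|_2$. In Duhamel's formula, use this bound and \eqref{Zelik} up to time $\tau_2$, and \eqref{late} afterwards. We find
\[
\mathcal N\le C\ell^2\tau_2^2S_1\eps\|\eta\|_2+C\ell\,\tau_2^{-\kappa'}\mathcal N,
\qquad\text{so}\qquad\mathcal N\le S_1^2\eps\|\eta\|_2 .
\]
Both solutions are bounded by $S_1\lambda^{-1}$ on $[0,T]$. Apply Duhamel's formula again, with the first $L^\infty$ bound of \eqref{Fper} for $\mu\ge T^{-4}$ and the second one for $\mu<T^{-4}$. The latter contribution can be absorbed, and we obtain
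\[
\|v(t)\|_\infty\le S_1^4\eps\lambda^{-1-s}\|\eta\|_2 .
\]
Thus $u(x,t)$ is Lipschitz on $\G'$, with a constant that has the right decay.

The map $u(x)\mapsto-u(-x)$ preserves the equations. It also preserves the law of the datum, whose spectral tensor $\eps^2|m|^2k^\perp\otimes k^\perp$ is even. By stationarity, the components of $u(x,t)$, $\tilde u(x,t)$ and $(u-\tilde u)(x,t)$ are symmetric random variables, so they have median zero. On $\G'$, the space-time H\"older norms of exponent $1/4$ of $\eps^{-1}\tilde u$ and $\eps^{-2}(u-\tilde u)$ are polynomial in $T$, by \eqref{Zelik} and \eqref{NSI}. We can therefore apply \eqref{conc}, with $a=\ell$, on a net of $T^C$ points. After removing from $\G'$ an event of probability $T^Ce^{-\ell^2/2}$, we have
\[
\|u(t)\|_\infty+\|\tilde u(t)\|_\infty\le S_1^5\eps\lambda^{-1-s}\qquad(t\le T).
\]
The gradient estimates recalled after \eqref{Zelik} now give (R1), with constant $S_1^{11}$.

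For two noises in this smaller event, the difference $G$ of the two tensors $u\otimes u$ satisfies $\|G\|_2+\lambda\|G\|_\infty\le CS_1^9\eps^2\lambda^{-1-2s}\|\eta\|_2$. Split the Duhamel integral at $t/2$ and use \eqref{Fper}. This gives
\[
\|(v-\tilde v)(t)\|_2+\lambda\|(v-\tilde v)(t)\|_\infty\le S_1^{10}\eps^2\lambda^{-s'}\|\eta\|_2 .
\]
A second application of \eqref{conc} on a net yields $\|(u-\tilde u)(t)\|_\infty\le S_1^{11}\eps^2\lambda^{-1-s'}$, after removing another event of probability $T^Ce^{-\ell^2/2}$.

Let $\G_T$ be what remains of $\G'$. For large $T$, we have $\PP(\G_T^c)\le\exp(-\ell^{1+b})$ and $S_1^{11}\le S$. This proves the Claim, and with it Proposition~\ref{prop:main}.\qed

\end{document}
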